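\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{Infinitely many graphical minimal cones in $\R^7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many singularity models for Lipschitz solutions of the minimal surface system in dimension four and codimension three, the setting of the Lawson--Osserman cone. For every $k\ge2$ there is a Lipschitz homogeneous solution $\R^4\to\R^3$ with an isolated singularity, Hopf invariant $k^2$ and density larger than $k/10$. Moreover, the number of non-congruent solutions with Hopf invariant $k^2$ tends to infinity with $k$. In contrast, there is no nontrivial solution with the same symmetry in codimension two.
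\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The graph of a map $u=(u^1,\dots,u^m)$ over a domain in $\R^n$ is stationary for area when
\begin{equation}\label{MSS}
\partial_i\big(\sqrt{\det g}\,g^{ij}\big)=0,\qquad
\partial_i\big(\sqrt{\det g}\,g^{ij}\partial_ju\big)=0,
\qquad g_{ij}=\de_{ij}+\langle\partial_iu,\partial_ju\rangle .
\end{equation}
By the monotonicity formula, every blow-up of a Lipschitz solution is a Lipschitz solution that is homogeneous of degree one. The same holds for every blow-down of an entire Lipschitz solution. The graphs of these homogeneous solutions, the \emph{graphical minimal cones}, therefore govern both the regularity theory of the Dirichlet problem and the Bernstein problem. This paper is concerned with the question of which cones occur.

In codimension one they are all flat, by the work of De Giorgi \cite{De} and Moser \cite{Mo}, and the Dirichlet problem has a smooth solution on every bounded mean convex domain \cite{JS}. They are also flat in every codimension when $n\le3$, by Barbosa \cite{Ba} and Fischer-Colbrie \cite{FC}.

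The first singularities appear for $n=4$. Lawson--Osserman \cite{LO} proved that if a $C^2$ map $\phi:\Sp^3\to\Sp^2$ is not null-homotopic, then the Dirichlet problem on the unit ball with data $R\phi$ has no Lipschitz solution for large $R$. Small data are solvable, so one expects a singular solution at an intermediate scale (see the discussion in \cite{Z}). For the Hopf map $\eta(z_1,z_2)=(2z_1\bar z_2,|z_1|^2-|z_2|^2)$ they found it:
\begin{equation}\label{LOcone}
u(z)=\frac{\sqrt5}{2}\,|z|\,\eta\Big(\frac z{|z|}\Big).
\end{equation}
This cone is area-minimizing by Harvey--Lawson \cite{HL}, and it is the blow-down of a smooth entire solution by Ding--Yuan \cite{DY}. It is the example against which the Bernstein theorem of Jost--Xin--Yang \cite{JXY} and the existence theorems of Ding--Jost--Xin \cite{DJX} are measured. Recently Ding--Zhang \cite{DZ} showed that, up to rotations, its link is isolated among minimal submanifolds of $\Sp^6$.

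Further cones were found by Xu--Yang--Zhang \cite{XYZ}, who composed Hopf fibrations with isometric minimal immersions of their bases into spheres. Over $\R^4$ this procedure gives a new cone only by raising the codimension. To the best of our knowledge, \eqref{LOcone} has remained since 1977 the only known non-flat graphical minimal cone in $\R^4\times\R^3$, up to congruence. In particular, only the two generators of $\pi_3(\Sp^2)=\mathbb Z$ were known to carry a cone, although the non-existence theorem applies to every nonzero class. We show that \eqref{LOcone} is the first member of an infinite sequence.

Write $z=|z|(\cos\om\,e^{i\alpha},\sin\om\,e^{i\beta})\in\CC^2$ with $\om\in[0,\frac\pi2]$, and consider maps into $\CC\times\R=\R^3$ of the form
\begin{equation}\label{ansatz}
u(z)=|z|\big(f_1(\om)\,e^{ik(\alpha-\beta)},\ f_2(\om)\big).
\end{equation}
The map \eqref{LOcone} has this form with $k=1$.

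\begin{theorem}\label{main}
For every integer $k\ge2$ there is a Lipschitz solution $u_k:\R^4\to\R^3$ of \eqref{MSS} of the form \eqref{ansatz} such that
\begin{itemize}
\item[(i)] $u_k$ is real analytic and nowhere zero on $\R^4\setminus\{0\}$;
\item[(ii)] the map $u_k/|u_k|:\Sp^3\to\Sp^2$ has Hopf invariant $k^2$;
\item[(iii)] the graph of $u_k$ has density larger than $k/10$ at the origin.
\end{itemize}
\end{theorem}

A reflection of $\R^4$ gives the classes $-k^2$. Thus the expectation of Lawson--Osserman holds, up to a homotopy of the boundary map in $\R^3\setminus\{0\}$, in all the classes $\pm k^2$. Moreover, Lipschitz solutions of the Dirichlet problem on the unit ball of $\R^4$, with analytic data in $\R^3$, can have isolated singularities of arbitrarily large density. Taking products and adding zero components, we see that the densities of graphical minimal cones are unbounded for every fixed $n\ge4$ and $m\ge3$.

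The homotopy class is far from determining the cone.

\begin{theorem}\label{many}
For every $N\ge1$ there is an integer $k_N$ such that for each $k\ge k_N$ there are $N$ Lipschitz solutions of \eqref{MSS} of the form \eqref{ansatz} which satisfy {\rm(i)} and {\rm(ii)}, and whose graphs are pairwise non-congruent in $\R^7$.
\end{theorem}

The last component in \eqref{ansatz} cannot be dispensed with.

\begin{theorem}\label{nonexist}
Let $k\ge2$, and let $u$ be a solution of \eqref{MSS} of the form \eqref{ansatz} which is smooth on $\R^4\setminus\{0\}$. If $f_2\equiv0$, then $u\equiv0$.
\end{theorem}

The ansatz \eqref{ansatz} is modelled on the Hopf construction for harmonic maps, see Smith \cite{Sm} and Eells--Ratto \cite{ER}. A harmonic map $\Sp^3\to\Sp^2$ of Hopf invariant $k^2$ is obtained simply by composing $\eta$ with a rational map of degree $k$. This relies on conformal invariance, which the area of a graph does not have. The cones in \cite{LO,XYZ} are found by solving an algebraic equation for the constant $|u|/|z|$. Here we have to solve a singular boundary value problem for two coupled functions, and to show that the resulting submanifold is a graph.

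Our strategy is the following. By the reduction of Hsiang--Lawson \cite{HsL}, the link of the cone corresponds to a geodesic in a three-dimensional orbit space which joins two singular orbits. The geodesics leaving the singular orbits over $\{z_2=0\}$ form a two-parameter family, which we compactify to a square. Along each of them we follow three functions. If these vanish simultaneously, then a reflection completes the geodesic, and the result is automatically a graph. We prove that the first of the three to vanish always does so transversally, and that each of them is prevented from vanishing first on one of three arcs covering the boundary of the square. Brouwer's theorem then gives a common zero. The least obvious of the boundary conditions is Lemma \ref{barrier}, whose barrier is suggested by the minimal graphs $w=\mathrm{const}\cdot(z_1\bar z_2)^k$. For Theorem \ref{many} we use that, as $k\to\infty$, the equations degenerate to those of $O(2)\times O(2)$-invariant minimal hypersurfaces in $\Sp^4$. The additional solutions come from the oscillation by which Hsiang \cite{Hs} constructed his minimal hyperspheres.

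We do not decide whether the other classes of $\pi_3(\Sp^2)$ carry cones, or whether there are cones without symmetry in codimension two. Nor do we settle the question in \cite{DJX} whether the slope $9$ of \eqref{LOcone} is optimal for the Bernstein problem.

In section 2 we reduce the problem to ordinary differential equations, and section 3 contains the comparison estimates. The three theorems are proved in sections 4, 5 and 6. Two elementary oscillation lemmas are collected in the appendix.

\section{Preliminaries}

Let $u:\R^4\to\R^3$ be homogeneous of degree one and smooth away from the origin. Then $u$ is Lipschitz. The expressions under the divergence in \eqref{MSS} are bounded, so if \eqref{MSS} holds on $\R^4\setminus\{0\}$, then it holds on $\R^4$ in the sense of distributions. This is the case if and only if the link $\Sigma=\mathrm{graph}_u\cap\Sp^6$ is minimal in $\Sp^6$. Equivalently, the position vector $F$ satisfies $\Delta_\Sigma F=-3F$ (see \cite{T}). The density of the cone is $\mathrm{vol}(\Sigma)/2\pi^2$.

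We write points of $\R^7=\CC^3\times\R$ as $(z_1,z_2,w,h)$. For a curve $\gamma=(a,b,c,h)$ in $\R^4$, put
\begin{equation}\label{defF}
F(t,\alpha,\beta)=\big(a(t)e^{i\alpha},\ b(t)e^{i\beta},\ c(t)e^{ik(\alpha-\beta)},\ h(t)\big),
\end{equation}
and
$$W(a,b,c)=a^2b^2+k^2c^2(a^2+b^2).$$

\begin{lemma}\label{reduction}
Suppose that $|\gamma|=1$ and $|\gamma'|^2=W>0$. Then $F$ is an immersion into $\Sp^6$ with volume element $W\,dt\,d\alpha\,d\beta$, and it is minimal if and only if
\begin{equation}\label{ODE}
\begin{aligned}
a''&=(b^2+k^2c^2-3W)\,a, &\qquad b''&=(a^2+k^2c^2-3W)\,b,\\
c''&=(k^2a^2+k^2b^2-3W)\,c, & h''&=-3Wh.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The induced metric is $W\,dt^2+a^2d\alpha^2+b^2d\beta^2+k^2c^2(d\alpha-d\beta)^2$, and its angular part has determinant $W$. Hence the volume element is as stated, and
$$W\Delta_\Sigma=\partial_t^2+b^2\partial_\alpha^2+a^2\partial_\beta^2+k^2c^2(\partial_\alpha+\partial_\beta)^2 .$$
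Now \eqref{ODE} is the equation $\Delta_\Sigma F=-3F$.
\end{proof}

We shall use the following form of the Knaster--Kuratowski--Mazurkiewicz lemma \cite{KKM}.

\begin{lemma}\label{KKM}
Let the boundary of a closed square $Q$ be divided by three points into closed arcs $\Gamma_1,\Gamma_2,\Gamma_3$. If closed sets $E_1,E_2,E_3\subset Q$ cover $Q$ and $E_i\cap\Gamma_i=\emptyset$ for each $i$, then $E_1\cap E_2\cap E_3\neq\emptyset$.
\end{lemma}

\begin{proof}
Let $d_i\ge0$ be continuous with zero set $E_i$. If the intersection is empty, then $d=(d_1,d_2,d_3)/\sum_i d_i$ maps $Q$ into the boundary of the standard simplex. Identify $Q$ with this simplex by a homeomorphism taking $\Gamma_i$ to the edge $\{x_i=0\}$. As $d_i>0$ on $\Gamma_i$, the map $d$ has no fixed point. This contradicts Brouwer's theorem.
\end{proof}

{\bf Notational conventions:} From now on $k\ge2$ is an integer. A prime denotes the derivative with respect to $t$. The parameters $(\ka,\mu)$ range over the square $Q=[0,1]^2$, and $\la=1-\mu$.

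\section{Comparison estimates for the reduced system}

We study the solutions of \eqref{ODE} which tend to $(\sqrt\ka,0,0,\sqrt{1-\ka})$ as $t\to-\infty$. In order to include the limiting values of the parameters, we normalize them and consider the system
\begin{equation}\label{sys}
\begin{aligned}
A''&=(B^2+k^2C^2-P)A, &\qquad B''&=(A^2+k^2C^2-P)B,\\
Z''&=(k^2A^2+k^2B^2-P)Z, & H''&=-PH,
\end{aligned}
\end{equation}
where
$$C=\mu Z,\qquad V=(A,B,C),\qquad P=3\ka W(V).$$

\begin{lemma}\label{family}
For each $(\ka,\mu)\in Q$ there is a solution of \eqref{sys} on a maximal interval $(-\infty,t^*)$, depending continuously on $(\ka,\mu)$, such that
\begin{equation}\label{asym}
\begin{aligned}
A&=1+O(e^{2t}), &\qquad B&=\la e^t\big(1+O(e^{2t})\big),\\
H&=1+O(e^{2t}), & Z&=e^{kt}\big(1+O(e^{2t})\big)
\end{aligned}
\end{equation}
as $t\to-\infty$. These expansions are uniform on $Q$ and may be differentiated. Moreover,
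\begin{equation}\label{constr}
\ka|V|^2+(1-\ka)H^2=1,\qquad \ka|V'|^2+(1-\ka)H'^2=\ka W(V),\qquad |V'|^2\le W(V),
\end{equation}
and $t^*=\infty$ if $\ka>0$.
\end{lemma}

\begin{proof}
Put $\xi=\la^2e^{2t}$, $\zeta=\mu^2e^{2kt}$ and $\mathcal D=2\xi\partial_\xi+2k\zeta\partial_\zeta$. We look for a solution
\begin{equation}\label{series}
A=\mathcal A(\xi,\zeta),\quad B=\la e^t\mathcal B(\xi,\zeta),\quad Z=e^{kt}\mathcal Z(\xi,\zeta),\quad H=\mathcal H(\xi,\zeta),
\end{equation}
where $\mathcal A,\mathcal B,\mathcal Z,\mathcal H$ are power series with constant term $1$. Then $B^2=\xi\mathcal B^2$ and $C^2=\zeta\mathcal Z^2$, and \eqref{sys} follows from
\begin{align*}
\mathcal D^2\mathcal A&=(\xi\mathcal B^2+k^2\zeta\mathcal Z^2-P)\mathcal A,\\
(\mathcal D^2+2\mathcal D)\mathcal B&=(\mathcal A^2-1+k^2\zeta\mathcal Z^2-P)\mathcal B,\\
(\mathcal D^2+2k\mathcal D)\mathcal Z&=\big(k^2(\mathcal A^2-1)+k^2\xi\mathcal B^2-P\big)\mathcal Z,\\
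\mathcal D^2\mathcal H&=-P\mathcal H .
\end{align*}
We work in the Banach algebra with norm $\|\sum f_{ij}\xi^i\zeta^j\|=\sum|f_{ij}|\ep^{i+j}$. On series without constant term, the operators on the left have inverses of norm at most $1$. Every term on the right contains a factor $\xi$ or $\zeta$, except those containing $\mathcal A^2-1=(\mathcal A+1)(\mathcal A-1)$. In these we replace $\mathcal A-1$ by $\mathcal D^{-2}$ applied to the right hand side of the first equation. After inverting the four operators we obtain an equivalent fixed point problem on the unit ball about $(1,1,1,1)$. The map has values within $O(\ep)$ of the center and Lipschitz constant $O(\ep)$. For small $\ep=\ep(k)$ it has a unique fixed point, which is continuous in $\ka$. This gives the solution for $t\le t_0$, with $t_0$ independent of $(\ka,\mu)$, together with \eqref{asym}. We continue it from $t_0$.

Let $e_1=\ka|V|^2+(1-\ka)H^2-1$ and $e_2=\ka(|V'|^2-W)+(1-\ka)H'^2$. Since $V''=\frac12\nabla W-PV$ and $W$ is homogeneous of degree four,
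$$e_1''=2e_2-2Pe_1,\qquad e_2'=-Pe_1'.$$
Near $-\infty$, the functions $e_1,e_2,P$ are power series in $e^{2t}$ without constant term. If $e_1$ vanishes to order $j$, then $e_2$ vanishes to order $j+1$, and hence so does $e_1$. Therefore $e_1=e_2=0$ near $-\infty$, and then everywhere by uniqueness. For $\ka>0$ this proves \eqref{constr} and shows that $V$ and $V'$ are bounded. As $Z$ and $H$ solve linear equations, it follows that $t^*=\infty$. For $\ka=0$ the function $|V'|^2-W$ is constant, hence zero.
\end{proof}

For $\ka>0$, the curve
\begin{equation}\label{gamma}
\gamma(t)=\big(\sqrt\ka\,V,\ \sqrt{1-\ka}\,H\big)(\sqrt\ka\,t)
\end{equation}
satisfies \eqref{ODE}, $|\gamma|=1$ and $|\gamma'|^2=W(a,b,c)$.

We set
$$\si=A+B,\qquad \de=A-B,\qquad \ell=AB'-BA',\qquad J=\si Z'-Z\si'.$$
The three functions mentioned in the introduction are $\de$, $H$ and $J$. By \eqref{asym} they are positive near $-\infty$, uniformly on $Q$, and $\ell,J\to0$ as $t\to-\infty$. From \eqref{sys},
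\begin{equation}\label{ident}
\si''=(k^2C^2+AB-P)\si,\qquad \de''=(k^2C^2-AB-P)\de,\qquad \ell'=AB\si\de .
\end{equation}
Where $\si>0$, we also put $p=AB/\si^2\le\frac14$ and $\rho=C/\si$. Then $\rho'=\mu J/\si^2$ and
\begin{equation}\label{Jprime}
J'=\si^3ZD,\qquad D=\frac{k^2(A^2+B^2-C^2)-AB}{\si^2}=k^2-(2k^2+1)p-k^2\rho^2 .
\end{equation}
Let $S$ be the first zero of $\de H$, and let $I=(-\infty,S]$. If there is no such zero, let $S=t^*$ and $I=(-\infty,t^*)$.

\begin{lemma}\label{signs}
The following statements hold.
\begin{itemize}
\item[(i)] If $\ka>0$, then $S<\infty$.
\item[(ii)] If $\mu=1$, then $\de>0$ on $I$. If $\mu=0$ or $\ka=0$, then $H>0$ on $I$.
\item[(iii)] On $I$ we have $A>0$ and $B\ge0$, and the functions $p$ and $|V|$ are nondecreasing. If $\mu<1$, then $B>0$ and $\ell>0$ on $I$.
\end{itemize}
\end{lemma}

\begin{proof}
On $I$ we have $H''\le0$, and so $H'\le0$. If $\ka>0$, both inequalities are strict near $-\infty$. Then $H$ cannot stay positive on $\R$, which proves (i).

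If $\mu=1$, then $B=0$, $\de=A$ and $(AH'-HA')'=-k^2C^2AH$. Hence $AH'-HA'<0$ on $I$. At a zero of $A$ in $I$ we would have $A'\le0$ and $H\ge0$, a contradiction. If $\ka=0$, then $H\equiv1$.

Let $\mu<1$. As long as $B>0$, the function $\ell$ is increasing on $I$ by \eqref{ident}, and thus positive. At a first zero of $B$ in $I$ we would have $\ell=AB'\le0$. So $A\ge B>0$ and $\ell>0$ on $I$. In particular $B/A\le1$ is increasing, and so is $p$. If $\mu=0$, then $(\de H'-H\de')'=AB\de H$. Hence $\de H'-H\de'>0$ on $I$, which excludes a zero of $H$.

Finally, for $\ka>0$ the monotonicity of $|V|$ follows from \eqref{constr} and $H'\le0$. For $\ka=0$ it follows from $(|V|^2)''=6W\ge0$.
\end{proof}

Since $(Z/\si)'=J/\si^2$, we obtain the following consequence:
\begin{equation}\label{mono}
\begin{gathered}
\text{on $I$, up to and including the first zero of $J$,}\\
\text{$Z$ is positive, $\rho$ is nondecreasing and $D$ is nonincreasing.}
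\end{gathered}
\end{equation}

We now treat the side $\ka=1$ of the square.

\begin{lemma}\label{barrier}
If $\ka=1$, then $J>0$ on $I$.
\end{lemma}

\begin{proof}
Suppose that $J$ has a first zero $T\in I$. Then $Z>0$ on $(-\infty,T]$. By \eqref{constr} we have $|V|=1$ and $|V\times V'|^2=W$. If $\mu=0$, then $D>0$, so $J$ is increasing. If $\mu=1$, then $J^2=W=k^2A^2C^2>0$. Both are impossible, so $0<\mu<1$, and $A,B,C,\ell$ are positive on $(-\infty,T]$.

Put $K=\mu J=\si C'-C\si'$ and
$$G=K-kC\de .$$
By \eqref{asym}, $G=C\big((2k-1)\la e^t+O(e^{2t})\big)>0$ near $-\infty$, while $G(T)\le0$. We obtain a contradiction by showing that $G'>0$ at every zero of $G$ in $(-\infty,T]$.

Write $y=AB$, so that
$$\si^2-\de^2=4y,\qquad \si^2+\de^2+2C^2=2,\qquad 1-\de^2=C^2+2y .$$
We have $\si\de'=\de\si'-2\ell$ and $\si C'=C\si'+K$. Inserting these in $\si\si'+\de\de'+2CC'=0$ gives $\si'=\de\ell-CK$. Hence
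$$\si(C\de)'=\de K(1-2C^2)-2C\ell(C^2+2y).$$
By \eqref{Jprime}, $K'=\si C\big(k^2(1-2C^2)-y\big)$. At a point where $K=kC\de$ we therefore get
\begin{equation}\label{Gprime}
\frac{\si}{C}\,G'=4k^2y(1-2C^2)-\si^2y+2k\ell(C^2+2y).
\end{equation}
In the orthonormal coordinates $(\si/\sqrt2,\de/\sqrt2,C)$, the identity $|V\times V'|^2=W$ reads
$$2\ell^2+K^2+\frac{(\de K+2C\ell)^2}{\si^2}=2y^2+k^2C^2(\si^2+\de^2).$$
For $K=kC\de$ it factors as
\begin{equation}\label{factor}
(\ell^2-y^2)\si^2=C^2(2ky-\ell)(k\si^2+k\de^2+2\ell).
\end{equation}
We claim that
\begin{equation}\label{key}
kC^2(2ky-\ell)<2ky\ell .
\end{equation}
This is clear if $\ell>2ky$. If $\ell\le2ky$, then by \eqref{factor} the left hand side is at most $\ell^2-y^2<2ky\ell$. Now \eqref{key} says that $k\ell(C^2+2y)>2k^2C^2y$. So \eqref{Gprime} yields
$$\frac{\si}{C}\,G'>y\big(4k^2(1-C^2)-\si^2\big)>0,$$
where we used $\si^2\le2(1-C^2)$. This completes the proof.
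\end{proof}

On the opposite side $\ka=0$ the function $H$ never vanishes, and the solution may blow up. The next lemma is the place where $k\ge2$ is needed.

\begin{lemma}\label{flat}
If $\ka=0$, then $\de$ or $J$ has a zero in $(-\infty,t^*)$.
\end{lemma}

\begin{proof}
If $\mu=0$, this follows from Lemma \ref{planar} applied to $(A,B)$. Let $\mu>0$, and suppose that $\de,J>0$ on $(-\infty,t^*)$. Then $p$ and $\rho>0$ are nondecreasing, and
$$\si''=(p+k^2\rho^2)\si^3 .$$
Hence $\si\ge1$, $\si'>0$ and $t^*<\infty$. If $D\ge0$ throughout, then $\rho\le1$. Otherwise $J$ is eventually decreasing by \eqref{mono}, so that $\rho'=\mu J/\si^2$ is bounded. In both cases $p,\rho,D$ have finite limits $p_*,\rho_*,D_*$ at $t^*$. Since the solution cannot be continued, $\si\to\infty$. Put $L=p_*+k^2\rho_*^2>0$. By Lemma \ref{osc}, $(t^*-t)\si\to\sqrt{2/L}$.

We have $(\si^2\rho')'=\si^4\rho D$. If $D_*\neq0$, integration shows that $(t^*-t)\rho'$ has a nonzero limit, contradicting the boundedness of $\rho$. Thus $D_*=0$, that is,
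$$L=k^2(1-2p_*)\ge2 .$$
The function $\varphi=\rho_*\si-C=(\rho_*-\rho)\si$ is positive. Using $C''=k^2(1-2p)\rho\,\si^3$ and $p\le p_*$, we find
\begin{align*}
\varphi''&=\si^3\big(\rho_*(p+k^2\rho^2)-k^2(1-2p)\rho\big)\\
&\le\si^3\big(\rho_*(p_*+k^2\rho^2)-(p_*+k^2\rho_*^2)\rho\big)
=-(k^2\rho\rho_*-p_*)\,\si^2\varphi .
\end{align*}
The coefficient $k^2\rho\rho_*-p_*$ tends to $L-2p_*\ge L-\frac12>L/8$. This contradicts Lemma \ref{osc}.
\end{proof}

\section{Existence of minimal cones}

For $N\ge1$, let $T_N=T_N(\ka,\mu)$ be the $N$-th zero of $J$ in $I$ if there is one, and $T_N=S$ otherwise. The zeros of $J$ are isolated, since $J$ is analytic. We say that $k$ is \emph{$N$-admissible} if for every $(\ka,\mu)\in Q$
\begin{equation}\label{adm}
T_N<t^*,\quad\text{and on $(-\infty,T_N]$ we have $Z>0$ and all zeros of $J$ are simple.}
\end{equation}

\begin{lemma}\label{oneadm}
Every $k\ge2$ is $1$-admissible. If $J(T_1)=0$, then $D(T_1)<0$.
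\end{lemma}

\begin{proof}
We have $T_1<t^*$ by Lemma \ref{signs}(i) and Lemma \ref{flat}, and $Z>0$ on $(-\infty,T_1]$ by \eqref{mono}. If $J(T_1)=0$, then $J'<0$ at some earlier time, where $D<0$ by \eqref{Jprime}. Since $D$ is nonincreasing, $D(T_1)<0$, and so $J'(T_1)<0$.
\end{proof}

\begin{proposition}\label{cone}
If $k$ is $N$-admissible, then there is a Lipschitz solution $u_{k,N}$ of \eqref{MSS} of the form \eqref{ansatz} which satisfies {\rm(i)} and {\rm(ii)} of Theorem \ref{main}. For this solution, the function $f_1(\om)/(\cos\om+\sin\om)$ has exactly $2N-1$ critical points in $(0,\frac\pi2)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a common zero.} Write $T=T_N$. The functions $\de$ and $H$ are nontrivial solutions of linear second order equations, so their zeros are simple. By \eqref{adm} the same holds for $J$ on $(-\infty,T]$. All three functions are positive near $-\infty$, uniformly on $Q$, and they depend continuously on $(\ka,\mu)$ in $C^1_{loc}$. Under a small change of the parameters, their zeros up to a time slightly beyond $T$ therefore move continuously, and no new zeros appear. It follows that $T$ is continuous on $Q$, and that the sets
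$$E_1=\{\de(T)=0\},\qquad E_2=\{H(T)=0\},\qquad E_3=\{J\text{ has $N$ zeros in }(-\infty,T]\}$$
are closed. They cover $Q$. By Lemma \ref{signs}(ii) and Lemma \ref{barrier}, they are disjoint from the arcs
$$\Gamma_1=\{\mu=1\},\qquad \Gamma_2=\{\mu=0\}\cup\{\ka=0\},\qquad \Gamma_3=\{\ka=1\},$$
respectively. Lemma \ref{KKM} gives a point of $E_1\cap E_2\cap E_3$, which must lie in the interior of $Q$. For these parameters,
$$\de(T)=H(T)=J(T)=0 .$$

\emph{Step 2: reflection.} Differentiating the first identity in \eqref{constr} at $T$ gives $\si\si'+2CC'=0$. Together with $\si C'-C\si'=0$ this implies $\si'(T)=C'(T)=0$. Hence the two solutions $(A,B,Z,H)(t)$ and $(B,A,Z,-H)(2T-t)$ of \eqref{sys} have the same Cauchy data at $T$, and
\begin{equation}\label{reflect}
(A,B,Z,H)(t)=(B,A,Z,-H)(2T-t)\qquad\text{for all }t\in\R .
\end{equation}
In particular $\ell(t)=\ell(2T-t)$. By Lemma \ref{signs}(iii) and \eqref{adm}, the functions $A,B,C,\ell$ are positive on $\R$.

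\emph{Step 3: the graph.} Let $\gamma=(a,b,c,h)$ be given by \eqref{gamma}, and write $(a,b)=s(\cos\om,\sin\om)$. Since $\ell>0$, the angle $\om$ is an analytic diffeomorphism from $\R$ onto $(0,\frac\pi2)$. Define $f_1(\om)=c/s$ and $f_2(\om)=h/s$, and let $u=u_{k,N}$ be given by \eqref{ansatz}. Over $\{z_1z_2\ne0\}$, the graph of $u$ is the cone over the immersion \eqref{defF}, which is minimal by Lemma \ref{reduction}.

Near $\{z_2=0\}$ we use the time variable of \eqref{sys} and put $\nu=\la e^te^{i\beta}\in\CC$. By \eqref{series} the immersion becomes
$$(\alpha,\nu)\mapsto\big(\sqrt\ka\,\mathcal Ae^{i\alpha},\ \sqrt\ka\,\mathcal B\nu,\ \sqrt\ka\,\mu\la^{-k}\mathcal Ze^{ik\alpha}\bar\nu^k,\ \sqrt{1-\ka}\,\mathcal H\big),$$
where the series are evaluated at $(|\nu|^2,\mu^2\la^{-2k}|\nu|^{2k})$. This map is analytic across $\nu=0$. Its first two components, divided by their length, give a local diffeomorphism to $\Sp^3$ along $\nu=0$. Hence $u$ extends analytically across $\{z_2=0,\ z_1\ne0\}$. By \eqref{reflect} the same is true across $\{z_1=0,\ z_2\neq0\}$. Thus $u$ is an analytic solution on $\R^4\setminus\{0\}$, and so a Lipschitz solution on $\R^4$.

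\emph{Step 4: the Hopf invariant.} We have $f_1>0$ on $(0,\frac\pi2)$, $f_1(0)=f_1(\frac\pi2)=0$, and $f_2(0)=-f_2(\frac\pi2)=\sqrt{(1-\ka)/\ka}>0$. So $u$ has no zero on $\Sp^3$, and
$$u/|u|=\big(\sin\theta(\om)\,e^{ik(\alpha-\beta)},\ \cos\theta(\om)\big)$$
with a continuous function $\theta$ such that $\theta(0)=0$ and $\theta(\frac\pi2)=\pi$. Deforming $\theta$ linearly to $2\om$, we see that $u/|u|$ is homotopic to $\psi\circ\eta$, where $\psi:\Sp^2\to\Sp^2$ multiplies the longitude by $k$. The Hopf invariant of $\psi\circ\eta$ is $(\deg\psi)^2=k^2$.

Finally, $f_1/(\cos\om+\sin\om)=\rho$. Its critical points are the zeros of $J$, and there are $2N-1$ of them by \eqref{reflect}.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{oneadm} and Proposition \ref{cone}, the map $u_k=u_{k,1}$ satisfies (i) and (ii). We estimate its density $\Theta$ by means of the curve $\gamma$ from Step 3, with time translated so that $\om(0)=\frac\pi4$. We have $|\gamma'|=\sqrt W\ge ksc$ and $|(sc)'|\le|\gamma'|$, and $sc\to0$ at both ends. Hence
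\begin{equation}\label{density}
\Theta=2\int_\R W\,dt\ge2k\int_\R sc\,|(sc)'|\,dt\ge2k\,(\max sc)^2 .
\end{equation}
By \eqref{ODE},
$$\tfrac12(s^2)''=a'^2+b'^2+a^2b^2+W(1-3s^2).$$
A bounded function on $\R$ is not strictly convex, and $s$ is even. So $s^2>\frac13$ at some $t_1\le0$, and $h^2<2s^2$ there. Also by \eqref{ODE},
$$s''=\big(\om'^2+2a^2b^2s^{-2}+k^2c^2-3W\big)s .$$
Therefore $(sh'-hs')'\le0$ on $(-\infty,0]$, and $h/s\ge0$ is nonincreasing there. Thus $h^2<2s^2$ on $[t_1,0]$. At $t=0$ we have $D<0$ by Lemma \ref{oneadm}, which means
$$c^2>\Big(1-\frac1{2k^2}\Big)s^2\ge\frac78\,s^2 .$$

If $c\ge0.9s$ at $t_1$, then $sc>0.3$ there. Otherwise $c=0.9s$ at some point of $(t_1,0)$. At that point $1=s^2+c^2+h^2<3.81s^2$, and so $sc>0.23$. In both cases \eqref{density} gives $\Theta>k/10$.
\end{proof}

\section{Non-uniqueness of minimal cones in a homotopy class}

After the first zero of $J$, the function $D$ need not be monotone. For large $k$ we replace this monotonicity by a comparison with the limiting system.

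\begin{lemma}\label{Nadm}
For each $N\ge1$, all sufficiently large $k$ are $N$-admissible.
\end{lemma}

\begin{proof}
In this proof we write $(A,B)=s(\cos\om,\sin\om)$ on $I$, so that $0\le\om\le\frac\pi4$ and $\ell=s^2\om'\ge0$. By \eqref{ident}, $(\ell^2)'=\frac14s^6(\sin^22\om)'$. Since $s\le|V|$ and $|V|$ is nondecreasing,
\begin{equation}\label{ellbound}
\ell\le\tfrac12|V|^3\qquad\text{on }I .
\end{equation}

\emph{Step 1: rescaling.} We have $D>0$ wherever $0\le2C\le s$. By \eqref{Jprime} and \eqref{mono}, $J$ and $Z$ stay positive on $I$ as long as $2C\le s$. If $2C<s$ on all of $I$, then $T_N=T_1$, and \eqref{adm} holds by Lemma \ref{oneadm}. So we may assume that there is a first time $t_1\in I$ with $2C=s$, and then $J,Z>0$ on $(-\infty,t_1]$. Put
$$R=|V(t_1)|,\qquad \tau=kR\,(t-t_1),\qquad X=s/R,\qquad Y=C/R,\qquad \hat\ka=\ka R^2\in[0,1].$$
We denote $d/d\tau$ by a dot, and the interval corresponding to $I\cap\{t\ge t_1\}$ by $\hat I$. Then $X(0)=2/\sqrt5$ and $Y(0)=1/\sqrt5$. By \eqref{constr},
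\begin{equation}\label{energy}
\dot X^2+\dot Y^2\le X^2Y^2+\frac{X^4}{4k^2}\qquad\text{on }\hat I .
\end{equation}

\emph{Step 2: bounded pieces.} Let $\Lambda\ge1$, and suppose that
\begin{equation}\label{bounded}
[0,\tau_1]\subset\hat I,\qquad \tau_1\le\Lambda,\qquad X^2+Y^2\le\Lambda^2\ \text{ on }[0,\tau_1].
\end{equation}
We claim that if $k$ is large in terms of $\Lambda$, then $Z>0$ and all zeros of $J$ are simple on this piece. All constants in this step depend only on $\Lambda$.

By \eqref{energy}, $|\dot X|\le2\Lambda X$ and $|\dot Y|\le\Lambda|Y|+\Lambda^2/k$. For large $k$, both $X$ and $Y$ are therefore bounded below on $[0,\tau_1]$ by a positive constant. In particular $Z>0$. By \eqref{ellbound}, $\dot\om=O(k^{-1})$. From \eqref{sys} and
$$s''=\big(\om'^2+2A^2B^2s^{-2}+k^2C^2-P\big)s$$
we obtain
\begin{equation}\label{limit}
\ddot X=(Y^2-3\hat\ka X^2Y^2)X+O(k^{-2}),\qquad
\ddot Y=(X^2-3\hat\ka X^2Y^2)Y+O(k^{-2}).
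\end{equation}
Since $\si=s(\cos\om+\sin\om)$, we also have
\begin{equation}\label{JD}
\frac{\mu J}{kR^3(\cos\om+\sin\om)}=X\dot Y-Y\dot X+O(k^{-1}),\qquad
\frac{\si^2D}{k^2R^2}=X^2-Y^2+O(k^{-2}).
\end{equation}
At a multiple zero of $J$ we have $J=D=0$, so $X-Y$ and $\dot X-\dot Y$ are $O(k^{-1})$ there. By \eqref{limit},
$$\ddot X-\ddot Y=-(XY+3\hat\ka X^2Y^2)(X-Y)+O(k^{-2}).$$
Gronwall's inequality then gives $X(0)-Y(0)=O(k^{-1})$, which is false for large $k$. This proves the claim.

\emph{Step 3: compactness.} Suppose that \eqref{adm} fails for a sequence $k\to\infty$ and corresponding parameters in $Q$. Passing to a subsequence, we may assume that $\hat\ka$, $\dot X(0)$ and $\dot Y(0)$ converge. By Step 2 we get a contradiction once we show that, for large $k$, we have $T_N<t^*$ and \eqref{bounded} holds up to the time $T_N$ with a fixed $\Lambda$.

Assume first that $\lim\hat\ka>0$. Then $T_N\le S<t^*$, and $X^2+Y^2\le1/\hat\ka$ by \eqref{constr}. It remains to bound the length of $\hat I$. If $[0,1]\subset\hat I$, then by Step 2 the function $XY$ is bounded below on $[0,1]$. So $\ddot H\le-\ep H$ there, with $\ep>0$ independent of $k$. As $H$ is nonincreasing, $\dot H(1)\le-\ep H(1)$. By concavity, $\hat I\subset[0,1+1/\ep]$.

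Assume now that $\hat\ka\to0$. Let $(x,y)$ be the solution of $\ddot x=xy^2$, $\ddot y=x^2y$ with the limiting initial data. By \eqref{energy} and the monotonicity of $|V|$, Lemma \ref{planar} applies. So there is an interval $[0,\tau_2]$ on which $(x,y)$ exists and $x-y$ has $N+1$ zeros. These zeros are simple, because $x-y\not\equiv0$ solves a linear equation. At consecutive ones, $x\dot y-y\dot x$ is nonzero with opposite signs.

Choose $\Lambda>\tau_2$ with $\Lambda^2>1+\max_{[0,\tau_2]}(x^2+y^2)$. As long as \eqref{bounded} holds and $\tau\le\tau_2$, equation \eqref{limit} and Gronwall's inequality show that $(X,Y)-(x,y)\to0$ in $C^1$. By continuity, \eqref{bounded} then holds for all $\tau_1\in\hat I\cap[0,\tau_2]$ when $k$ is large. If $\hat I$ ends at or before $\tau_2$, then the solution is bounded up to that end, and so $T_N\le S<t^*$. Otherwise \eqref{JD} shows that $J$ has at least $N$ zeros in $[0,\tau_2]$. In both cases $T_N<t^*$, and $T_N$ corresponds to a time in $[0,\tau_2]$. This completes the proof.
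\end{proof}

\begin{lemma}\label{noncong}
If the graphs of $u_{k,N}$ and $u_{k',N'}$ are congruent in $\R^7$, then $(k,N)=(k',N')$.
\end{lemma}

\begin{proof}
A congruence fixes the origin, which is the only singular point. So it is an element $\Phi\in O(7)$ taking the first link $\Sigma$ to the second link $\Sigma'$. Let $\mathbb T_k\subset SO(7)$ be the two-torus acting on $z_1,z_2,w,h$ with the weights $(1,0)$, $(0,1)$, $(k,-k)$, $(0,0)$. The span of $\Sigma'$ is $\mathbb T_{k'}$-invariant and projects nontrivially to each weight space, so it is $\R^7$. Hence the stabilizer of $\Sigma'$ in $O(7)$ acts effectively on $\Sigma'\cong\Sp^3$. A three-torus cannot act effectively on $\Sp^3$, since it would have a free orbit, which would be open and closed. Thus $\mathbb T_{k'}$ and $\Phi\mathbb T_k\Phi^{-1}$ are maximal tori of this stabilizer. They are conjugate in it, so we may assume that they are equal.

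Then $\Phi$ maps weight spaces to weight spaces. The weights of $z_1$ and $z_2$ are primitive, while that of $w$ is $k\ge2$ times a primitive weight. Therefore $k=k'$, the map $\Phi$ preserves $|w|$, and it preserves or exchanges $|z_1|$ and $|z_2|$. On each link,
$$\frac{|w|}{|z_1|+|z_2|}=\frac{f_1(\om)}{\cos\om+\sin\om}.$$
Counting the critical points of this function of $\om$ gives $N=N'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
By Lemma \ref{Nadm}, every large $k$ is $j$-admissible for $j=1,\dots,N$. Proposition \ref{cone} gives solutions $u_{k,1},\dots,u_{k,N}$, and their graphs are pairwise non-congruent by Lemma \ref{noncong}.
\end{proof}

\section{A non-existence result in codimension two}

\begin{proof}[Proof of Theorem \ref{nonexist}]
Suppose that $f_2\equiv0$ and $f_1\not\equiv0$. Continuity of $u$ gives $f_1(0)=f_1(\frac\pi2)=0$. So the link is described by a regular curve $(a,b,c)$ in $\Sp^2$ from $(1,0,0)$ to $(0,1,0)$, with $a,b>0$ in its interior. We parametrize it with speed $\sqrt W$. Since $\sqrt W$ is bounded by a multiple of the distance to either endpoint, the parameter runs over $\R$.

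By Lemma \ref{reduction}, the curve is a trajectory of the mechanical system on $\Sp^2$ with potential $-W/2$. The equilibrium $(1,0,0)$ is hyperbolic, with exponents $\pm1$ and $\pm k$, and our trajectory lies in its two-dimensional unstable manifold. Near the equilibrium, this manifold is parametrized by the series \eqref{series} with $\ka=1$, in the coordinates $(\la e^t,\mu e^{kt})$, where for the moment $\la,\mu$ are arbitrary real numbers. For our trajectory $\la>0$ and $\mu\neq0$. After changing the sign of $c$ if necessary and translating time, we have $\mu>0$ and $\la+\mu=1$. So the curve is the solution $V$ of Lemma \ref{family} with parameters $(1,\mu)$.

Let $t_1$ be the time at which $\om=\frac\pi4$. On $(-\infty,t_1]$ we have $A,B,\ell>0$ and $\de\ge0$. For $0<\mu<1$, the proof of Lemma \ref{barrier} uses no other property of the interval $I$. Hence $J>0$ and $C>0$ on $(-\infty,t_1]$. This shows that $f_1(\frac\pi4)\neq0$, and that $|f_1(\om)|/(\cos\om+\sin\om)$ has positive derivative at $\frac\pi4$. Exchanging $z_1$ with $z_2$ and conjugating $w$ gives a solution with profile $f_1(\frac\pi2-\om)$. Applied to this solution, the same argument shows that the derivative is negative. This is a contradiction.
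\end{proof}

\section{Appendix: Oscillation lemmas}

\begin{lemma}\label{osc}
Let $\si>0$ satisfy $\si''=q\si^3$ on $[t_0,t^*)$, where $\si\to\infty$ and $q\to L\in(0,\infty)$ as $t\to t^*$. Then $t^*<\infty$ and $(t^*-t)\si\to\sqrt{2/L}$. If moreover a positive $C^2$ function $\varphi$ satisfies $\varphi''\le-q_1\si^2\varphi$ with $q_1\to L_1$, then $L_1\le L/8$.
\end{lemma}

\begin{proof}
Near $t^*$ the function $\si$ is convex and increasing, and $d(\si'^2)/d\si=2q\si^3$. Hence $\si'^2/\si^4\to L/2$, that is, $(1/\si)'\to-\sqrt{L/2}$. This gives the first assertion. If $L_1>L/8$, then $-\varphi''/\varphi\ge\Lambda(t^*-t)^{-2}$ near $t^*$ for some $\Lambda>\frac14$. The solutions of the Euler equation $\psi''+\Lambda(t^*-t)^{-2}\psi=0$ have zeros accumulating at $t^*$. By Sturm's comparison theorem $\varphi$ has a zero, a contradiction.
\end{proof}

The next lemma expresses the classical oscillation of $O(2)\times O(2)$-invariant minimal hypersurfaces in $\R^4$ about the Clifford cone (see \cite{Al}). We include a proof in the form that we need.

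\begin{lemma}\label{planar}
Let $(x,y)$ solve $x''=xy^2$, $y''=x^2y$ on a maximal interval $[t_0,t^*)$. Suppose that at $t_0$ we have $x,y>0$, $x'^2+y'^2\le x^2y^2$ and $(x^2+y^2)'\ge0$. Then $x,y>0$ on $[t_0,t^*)$, and $x-y$ has infinitely many zeros.
\end{lemma}

\begin{proof}
The quantity $x'^2+y'^2-x^2y^2$ is constant. So $|x'|,|y'|\le|xy|$ throughout, and $x,y$ stay positive. The function $x^2+y^2$ is strictly convex and nondecreasing. It tends to infinity, by convexity if $t^*=\infty$ and by maximality otherwise. Put $\si=x+y$, $\de=x-y$, $p=xy/\si^2$ and $\ell=xy'-yx'$. Then $\si\to\infty$, $\si'\le\sqrt2\,xy$, and
$$\si''=p\si^3,\qquad \de''=-p\si^2\de,\qquad \ell'=xy\si\de,\qquad (\de/\si)'=-2\ell/\si^2 .$$

Suppose that $\de$ has finitely many zeros. By symmetry we may assume that $\de>0$ near $t^*$, so that $\ell$ is increasing there. If $\ell\le0$ near $t^*$, then $\de/\si\ge\ep>0$ and $\ell'\ge\ep\si^2\si'/\sqrt2$. This forces $\ell\to\infty$, which is absurd. Hence $\ell>0$ near $t^*$, and $p=\frac14(1-\de^2/\si^2)$ increases to a limit $p_*>0$. Lemma \ref{osc} with $\varphi=\de$ and $L=L_1=p_*$ gives a contradiction.
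\end{proof}

\end{document}
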